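\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fv}{\mathfrak v}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
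\newcommand{\vp}{\varphi}

\begin{document}

\title[Spherical and hyperbolic Apollonian packings]
{The local-global conjecture for spherical and hyperbolic Apollonian packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an integral Euclidean, spherical or hyperbolic Apollonian packing misses only $O(N^{54/55})$ admissible integers up to $N$. We also show that the full local-global conjecture of Eriksson and Lagarias fails for infinitely many hyperbolic packings.
\end{abstract}

\keywords{Apollonian packing, thin group, circle method, local-global principle, reciprocity obstruction}
\subjclass[2020]{11D85, 11E16, 11P55, 52C26}

\maketitle

\section{Introduction}

In \cite{GLMWY}, Graham, Lagarias, Mallows, Wilks and Yan asked which integers occur as curvatures in an Apollonian circle packing. For a primitive integral packing of the Euclidean plane, Fuchs \cite{Fu} determined the congruence obstructions, and Bourgain and Fuchs \cite{BF} proved that the curvatures have positive density. Bourgain and Kontorovich \cite{BK} then showed by the circle method that only $O(N^{1-\eta})$ admissible integers up to $N$ are missed, for some $\eta>0$. Their theorem was extended to other Euclidean packings in \cite{Zh,FSZ}. In the opposite direction, Haag, Kertzer, Rickards and Stange \cite{HKRS} discovered that infinitely many admissible integers can be missed; see also \cite{RS,SSWWZ}.

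We take up these questions on the sphere and in the hyperbolic plane. Let
$$F(a,b,c,d)=2(a^2+b^2+c^2+d^2)-(a+b+c+d)^2$$
be the Descartes form. The curvature of a circle of radius $r$ is $1/r$ in Euclidean geometry, $\cot r$ in spherical geometry and $\coth r$ in hyperbolic geometry. The curvatures of four mutually tangent circles satisfy $F=0$, $F=-4$ and $F=4$ respectively \cite{LMW}. In each geometry, exchanging the first circle for the other circle tangent to the remaining three acts on curvatures by
$$S_1(a,b,c,d)=(2(b+c+d)-a,\,b,\,c,\,d),$$
and $S_2,S_3,S_4$ are defined likewise. Let $\Gamma$ be the group generated by the $S_i$ and the permutations of the coordinates. An integral packing is then described by an orbit $\cO\subset\Z^4$ of $\Gamma$.

We allow any orbit, and write $k$ for the constant value of $F$ on it. The orbit is \emph{primitive} if its quadruples have greatest common divisor $1$. Let $\cK$ be the set of all entries of the quadruples in $\cO$, which we call \emph{curvatures}. An integer is \emph{admissible} if, for every $q\ge1$, it is congruent modulo $q$ to some curvature. Let $\cA$ be the set of admissible integers. Eriksson and Lagarias \cite[\S1]{EL} put forward the following expectation.

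\begin{conjecture}[Local-Global Conjecture]\label{conj}
For every integral spherical or hyperbolic Apollonian packing:
\begin{enumerate}
\item[(a)] the congruence conditions defining $\cA$ involve only powers of $2$ and $3$;
\item[(b)] every sufficiently large admissible integer is a curvature.
\end{enumerate}
\end{conjecture}

Our main theorem proves (a), and proves (b) outside a sparse set.

\begin{theorem}\label{main}
Let $\cO$ be a primitive orbit whose curvatures are unbounded above. Then $\cA$ is a union of residue classes to a modulus of the form $2^i3^j$, and
$$\#\{1\le n\le N:\ n\in\cA,\ n\notin\cK\}\ll_{\cO}N^{1-\frac1{55}}.$$
\end{theorem}

The exceptional set cannot be removed, because (b) is false.

\begin{theorem}\label{false}
Let $r$ be a positive integer with $r\equiv2\pmod{24}$. In the hyperbolic packing generated by
$$(-r,\ r+1,\ r^2+r-1,\ r^2+r),$$
every odd integer is admissible, but no integer $2x^2-1$ with $x\ge1$ is a curvature.
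\end{theorem}

\begin{remark}
The hypotheses of Theorem \ref{main} are only normalizations. A nonzero orbit has unbounded curvatures, so the theorem applies to $\cO$ or to $-\cO$ after the common divisor is removed. When $k=\pm4$ this divisor is $1$ or $2$.
\end{remark}

\begin{remark}
As far as we know, even positive density is new for general spherical and hyperbolic packings. For $k=0$, Theorem \ref{main} gives a numerical exponent in the theorem of \cite{BK}, and we know of no earlier one. The proof allows any number below $3/164$ in place of $1/55$. By Theorem \ref{false}, no number above $1/2$ is possible in general.
\end{remark}

\begin{remark}
The circles tangent to a circle of curvature $a$ have curvatures $g(y)-a$, where $g$ is a binary quadratic form. This goes back to \cite{GLMWY} and Sarnak \cite{Sa}, and forms of this kind appear for $k\ne0$ in \cite{EL}. Running the circle method over many such forms, with an $L^2$ estimate that uses Kloosterman sums, is the strategy of Bourgain \cite{Bo} and of \cite{BK}. We follow it, but we need no spectral gap. Equidistribution in residue classes comes from one extra layer of tangent circles, and the only fact we quote about the thin group is Boyd's circle count \cite{Bo1,Bo2}.
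\end{remark}

\begin{remark}
The form $g$ has discriminant $k-4a^2$. For $k=0$ all these forms belong to $\mathbb Q(i)$. For $k\neq0$ the field moves with $a$, and the singular series is no longer absolutely convergent. Ghosh and Sarnak \cite{GS} meet a similar family of discriminants in their variance estimate for Markoff surfaces. To retain a power saving we bound the singular series from below with a mollifier, as is done in zero density estimates (Lemma \ref{positive}).
\end{remark}

\begin{remark}
The first example in Theorem \ref{false} is the packing $(-2,3,5,6)$, which misses $1,7,17,31,49,\dots$. The proof follows the idea of \cite{HKRS} that a quadratic symbol propagates along tangencies. Our symbol is supported on the primes dividing $a+1$. It is built from Hilbert symbols, so that imprimitive forms cause no trouble. We have found no obstruction of this kind on the sphere, and Conjecture \ref{conj}(b) remains open for spherical packings.
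\end{remark}

\section{Setup and the Circle Method}

Until Section \ref{secfalse}, $\cO$ is as in Theorem \ref{main}. We write $e(z)=e^{2\pi iz}$, and $\E$ denotes an average. The functions $\mu,\tau,\tau_4,\omega,\Omega$ have their usual meanings. The number $\ve>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\cO$, on $\ve$, and on the local datum and the number $\eta$ fixed below.

\subsection{Circles and quadratic forms}

To a quadruple $(a,b,c,d)$ we attach the \emph{pair} $(a,g)$, where $g$ is the binary quadratic form with
$$g(1,0)=a+b,\qquad g(0,1)=a+c,\qquad g(1,1)=a+d.$$
This is a linear bijection between integral quadruples and integral pairs. Let $\cC$ be the set of pairs coming from $\cO$. We write $[g_1,g_2,g_3]$ for $g_1y_1^2+g_2y_1y_2+g_3y_2^2$, and $H$ for the Hessian of $g$, so that $2g(y)=y^tHy$. A computation gives
$$\Delta:=\det H=-\operatorname{disc}g=4a^2-k.$$
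Two pairs $(a,g)$ and $(a,g\circ\gamma)$ with $\gamma\in\mathrm{GL}_2(\Z)$ are called \emph{equivalent}. For a primitive vector $u$, define a \emph{move}
\begin{equation}\label{move}
T_u(b,f)=(a,g),\qquad a=f(u)-b,\qquad g(y)=f(y)+(a-b)\det(u,y)^2 .
\end{equation}
Since $g(u)=f(u)=a+b$, the map $T_u$ is an involution.

\begin{lemma}\label{moves}
The set $\cC$ is stable under equivalence and under every $T_u$. In particular, $g(y)-a\in\cK$ whenever $(a,g)\in\cC$ and $y$ is primitive.
\end{lemma}
\begin{proof}
Interchanging $b$ and $c$, interchanging $c$ and $d$, and applying $S_4$ replace $g(y_1,y_2)$ by $g(y_2,y_1)$, $g(y_1-y_2,-y_2)$ and $g(y_1,-y_2)$ respectively. These substitutions generate $\mathrm{GL}_2(\Z)$. The move $T_{(1,0)}$ interchanges the first two entries of the quadruple, and $T_u$ is its conjugate by a matrix in $\mathrm{SL}_2(\Z)$ with first column $u$.
\end{proof}

\subsection{The counting function}\label{ensemble}

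Call a prime \emph{small} if it is below $500$, and \emph{large} otherwise. A positive integer is \emph{good} if it is a product of distinct large primes, and $\sum^\flat$ denotes a sum over good integers.

Suppose that integers $s_p\ge0$ are given, with $s_p=0$ for all large $p$. Put $W=\prod_{p<500}p^{2s_p+1}$ and
$$\cY_p(g)=\{y\in\Z_p^2:\ y\not\equiv0\ (\mathrm{mod}\ p),\ \ Hy\not\equiv0\ (\mathrm{mod}\ p^{s_p+1})\}.$$
When this set is nonempty, let $\rho_p(a,g;n)$ be the density at $n\in\Z_p$ of the distribution of $g(y)-a$, for $y$ uniformly distributed in $\cY_p(g)$ (see Lemma \ref{density}). A \emph{local datum} is a choice of the $s_p$ together with a pair $(a_*,g_*)\in\cC$ for which $\cY_p(g_*)\ne\emptyset$ at all small $p$. We set
$$\rho_W(n)=\prod_{p<500}\rho_p(a_*,g_*;n).$$
Lemma \ref{cover} will show that finitely many sets $\{\rho_W>0\}$ cover $\cA$, so we fix one local datum.

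Let $N$ be large. Fix $\eta$ with $1/55<\eta<3/164$, and put
$$Q=N^\eta,\qquad U=N^{3/164},\qquad B=U^{10/3},\qquad A=\lceil 7BU^2\rceil .$$
These choices are made so that
\begin{equation}\label{param}
B^{3/10}=U,\qquad A^2U^2N^{3/4}\asymp N/U .
\end{equation}
In Lemma \ref{base} we construct a set $\cB$ of at least $B^{13/10}$ pairwise inequivalent pairs $(b,f)\in\cC$, $f=[f_1,f_2,f_3]$, such that
\begin{enumerate}
\item[(B1)] $T_{(0,1)}(b,f)\equiv(a_*,g_*)\pmod W$;
\item[(B2)] the entries of the corresponding quadruple lie in $[1,B]$, and $b>|k|$;
\item[(B3)] no large prime divides both $f_1$ and $f_2$.
\end{enumerate}
For $(b,f)\in\cB$, let $\ell$ run over the integers with $2\le\ell\le U$, $\ell\equiv1\pmod W$ and $(\ell,f_1)=1$. Put $\sigma=1$ if $f_2\ge0$ and $\sigma=-1$ otherwise. Let $\cT=\cT(b,f,\ell)$ be the set of $t$ with
$$1\le\sigma t\le U,\qquad W\mid t,\qquad(t,\ell)=1,$$
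such that no large prime divides both $f(t,\ell)$ and $4b^2-k$. Our ensemble is
$$\fF=\{\vp=(b,f,u):\ (b,f)\in\cB,\ u=(t,\ell),\ t\in\cT(b,f,\ell)\}.$$
To $\vp\in\fF$ we attach the pair $(a,g)=T_u(b,f)\in\cC$ and the number $\Delta=4a^2-k$. The same objects for $\vp'$ are written $a',g',\Delta'$. By (B1), $(a,g)\equiv(a_*,g_*)\pmod W$. By Lemma \ref{family}, $g$ is positive definite and is nonzero modulo every large prime, and $|k|<a\le A$.

Let $\cY_\vp=\prod_p\cY_p(g)\subset\Zh^2$, and let $\fv_\vp$ be its Haar measure. A large prime contributes the factor $1-1/p$ to $\fv_\vp$ if $p\mid\Delta$, and $1-1/p^2$ otherwise. Hence $N^{-\ve}\ll\fv_\vp\le1$. Define
$$R(n)=\E_{\vp\in\fF}\ w_\vp\sum_{y\in\Z^2\cap\cY_\vp}\one\{g(y)-a=n\},\qquad w_\vp=\frac{\sqrt\Delta}{2\pi\fv_\vp}\ll AN^\ve .$$
By Lemma \ref{moves}, $n$ is a curvature as soon as $R(n)\ne0$.

\subsection{The circle method}

Let $\cY_\vp'\supset\cY_\vp$ be the subset of $\Zh^2$ obtained by keeping only the conditions at the primes $p\mid W\Delta$. At every other prime the condition is just $p\nmid y$. So we approximate the indicator function of $\cY_\vp$ by
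$$\lambda_\vp(y)=\one_{\cY'_\vp}(y)\sum_{\substack{d\le U,\ d\mid y\\ (d,W\Delta)=1}}\mu(d).$$
The set $\cY_p(g)$ is the complement of a union of two lattices. By inclusion and exclusion,
\begin{equation}\label{lattices}
\lambda_\vp=\sum_L\pm\one_L,
\end{equation}
where $L$ runs over a list of $O(UN^\ve)$ sublattices of $\Z^2$, each of index $N^{O(1)}$. Put
$$\Phi_\vp(z)=w_\vp\sum_{y\in\Z^2}\lambda_\vp(y)\,e\big((g(y)-a)z\big),\qquad \Phi(z)=\E_\vp\Phi_\vp(z)=\sum_{n>-A}\widetilde R(n)e(nz),$$
for $\operatorname{Im}z>0$. The coefficient $\widetilde R(n)$ is our approximation to $R(n)$.

The behavior of $\Phi_\vp$ near a rational point $x\in\mathbb Q/\Z$ is governed by
$$\tilde c_\vp(x)=\frac1{\fv_\vp}\int_{\Zh^2}\lambda_\vp(y)\,e\big((g(y)-a)x\big)\,dy,\qquad c_\vp(x)=\frac1{\fv_\vp}\int_{\cY_\vp}e\big((g(y)-a)x\big)\,dy .$$
We write $\tilde c=\E_\vp\tilde c_\vp$ and $c=\E_\vp c_\vp$. By Lemma \ref{density}, $c_\vp(x)$ vanishes unless $x$ has denominator $q_0m$ with $q_0\mid W$ and $m$ good. Let $\fM_m$ be the set of these $x$ for a given $m$. Fourier inversion at each prime gives
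\begin{equation}\label{inversion}
\sum_{x\in\fM_m}c_\vp(x)e(-nx)=\rho_W(n)\psi_{\vp,m}(n),\qquad\psi_{\vp,m}(n):=\prod_{p\mid m}\big(\rho_p(a,g;n)-1\big).
\end{equation}
The centers of the major arcs are the $O(Q^2)$ points of $\fM=\bigcup_{m\le Q}\fM_m$. We define the main term and the error term by
$$\cM(n)=\sum_{x\in\fM}c(x)e(-nx)=\rho_W(n)\sideset{}{^\flat}\sum_{m\le Q}\E_\vp\,\psi_{\vp,m}(n),\qquad\cE(n)=\widetilde R(n)-\cM(n).$$
Section \ref{major} bounds $\cM(n)$ from below for almost all $n$ with $\rho_W(n)>0$ (Proposition \ref{majorprop}). Sections \ref{minor}--\ref{secI4} bound the mean square of $\cE$ (Proposition \ref{minorprop}). Theorem \ref{main} is deduced in Section \ref{secmain}, and Theorem \ref{false} is proved in Section \ref{secfalse}.

\section{Some Lemmas}

We begin with two elementary counting tools.

\begin{lemma}\label{ellipse}
Let $g$ be a positive definite binary form of discriminant $-\Delta$ with minimum $m_0$ on $\Z^2\setminus\{0\}$, and let $Y>0$. There are $O(Y/\sqrt\Delta+\sqrt{Y/m_0})$ nonzero vectors $y\in\Z^2$ with $g(y)\le Y$, and $O(1+Y/\sqrt\Delta)$ of them are primitive.
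\end{lemma}
\begin{proof}
After reduction, $g=m_0(y_1+\theta y_2)^2+\frac{\Delta}{4m_0}y_2^2$ with $m_0\ll\sqrt\Delta$. The row $y_2=0$ gives at most $2\sqrt{Y/m_0}$ nonzero vectors, at most two of them primitive. There are at most $4\sqrt{m_0Y/\Delta}$ other rows. They occur only if $Y\gg m_0$, and then each has $O(\sqrt{Y/m_0})$ points.
\end{proof}

The second tool is Legendre's sieve. Let $P$ be good, and for each $p\mid P$ let $\Xi_p$ be a set of at most three residue classes modulo $p$. Among $X$ consecutive terms of an arithmetic progression with difference prime to $P$, the number avoiding every $\Xi_p$ is
\begin{equation}\label{legendre}
X\prod_{p\mid P}\Big(1-\frac{|\Xi_p|}p\Big)+O(4^{\omega(P)}).
\end{equation}
The product is $\gg P^{-\ve}$, and the error is $O(P^\ve)$.

\medskip

The next three lemmas are local. Let $\overline\cC$ be the closure of $\cC$ in the space of pairs over $\Zh$, and let $\overline\cK$ be the closure of $\cK$ in $\Zh$. Then $\cA=\Z\cap\overline\cK$, and by compactness $\overline\cK$ is the set of first coordinates of the elements of $\overline\cC$. By continuity, $\overline\cC$ is stable under $T_u$ for every $u\in\Zh^2$ that is primitive at each prime. Since the moves are involutions, this gives the following principle:
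\begin{quote}
any sequence of an even number of moves over $\Z_p$ may be applied to the $p$-component of an element of $\overline\cC$, leaving its other components unchanged.
\end{quote}

\begin{lemma}\label{twothree}
Whether an element of $\Zh$ lies in $\overline\cK$ depends only on its components at $2$ and $3$.
\end{lemma}
\begin{proof}
Let $p\ge5$ and $\nu\in\Z_p$, and let $(b,f)$ be the $p$-component of an element of $\overline\cC$. Since $\overline\cK$ is closed, it suffices to reach a pair with first coordinate $\nu$ in an even number of moves.

If $f\equiv0\pmod p$, then $b$ is a unit because $\cO$ is primitive. A move then produces a form congruent to $-2b\det(u,y)^2$, which is nonzero modulo $p$. A form that is nonzero modulo $p$ takes at least $(p+1)/2\ge3$ values modulo $p$ on primitive vectors. So one more move reaches a pair $(a,g)$ with $p\nmid4a^2-k$.

Now $g$ is unimodular and represents every unit of $\Z_p$. A move can therefore produce any first coordinate $a'$ with $p\nmid a+a'$. Among these $p-1\ge4$ residues we can choose one with $p\nmid(4a'^2-k)(a'+\nu)$. We do this once or twice, so that the total number of moves is odd. A last move produces $\nu$.
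\end{proof}

\begin{lemma}\label{density}
Let $(a,g)$ be a pair over $\Z_p$ with $\cY_p(g)\ne\emptyset$.
\begin{enumerate}
\item[(i)] The density $\rho_p(a,g;n)$ exists and depends only on $a,g,n$ modulo $p^{2s_p+1}$. It has mean $1$ in $n$, and it is positive at $n=g(y)-a$ for each $y\in\cY_p(g)$.
\item[(ii)] If $p$ is large, then $|\rho_p(a,g;n)-1|\le\frac2p\,\big(p,\Delta(n+a)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $s=s_p$. The set $\cY_p(g)$ is a union of balls $y+p^{s+1}\Z_p^2$. If $Hy=p^jh$ with $h$ primitive and $j\le s$, then
$$g(y+p^{s+1}z)=g(y)+p^{s+1+j}\big(h\cdot z+p^{s+1-j}g(z)\big).$$
The last bracket is an isometry of $\Z_p$ in one of the coordinates of $z$. So the ball is mapped uniformly onto $g(y)+p^{s+1+j}\Z_p$. This proves (i).

For (ii) we count solutions modulo $p$. If $p\nmid\Delta$ and $\chi=\big(\frac{-\Delta}p\big)$, the density is $p/(p+\chi)$ when $p\nmid n+a$, and at most $2$ otherwise. If $p\mid\Delta$, then $g$ has rank one modulo $p$, and the density is at most $2p/(p-1)\le3$.
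\end{proof}

\begin{lemma}\label{cover}
There are finitely many local data whose sets $\{n\in\Zh:\rho_W(n)>0\}$ cover $\overline\cK$.
\end{lemma}
\begin{proof}
These sets are open, so it suffices to cover one point $\nu\in\overline\cK$. Take $(\nu,f)\in\overline\cC$. Suppose that $f=0$ at a small prime $p$. Then $\nu$ is a unit at $p$. For a unit $\epsilon\ne\pm1$ of $\Z_p$, we have
$$T_{(\epsilon,0)}T_{(1,0)}(\nu,0)=\big(\nu,\,2\nu(\epsilon^2-1)y_2^2\big).$$
Hence we may assume that $f\ne0$ at every small prime. Choose a primitive $u$ with $f(u)\ne0$ at these primes, and let $(a,g)=T_u(\nu,f)$. Then $g(u)=f(u)$ and $g(u)-a=\nu$.

For small $p$, let $s_p$ be the valuation of $2g(u)=u^tHu$, so that $u\in\cY_p(g)$. Choose $(a_*,g_*)\in\cC$ congruent to $(a,g)$ modulo $W$. Then $\rho_W(\nu)>0$ by Lemma \ref{density}(i).
\end{proof}

We turn to the ensemble. Boyd proved that the Apollonian packing of a Euclidean curvilinear triangle has $X^{\delta+o(1)}$ circles of curvature at most $X$ \cite{Bo2}, where $\delta>1.3001$ is an absolute constant \cite{Bo1}.

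\begin{lemma}\label{base}
For large $B$, there are at least $B^{13/10}$ pairwise inequivalent pairs in $\cC$ satisfying {\rm(B1)--(B3)}.
\end{lemma}
\begin{proof}
Call a quadruple positive if its entries are positive. If the $i$-th entry of a positive quadruple is not strictly the largest, then $S_i$ makes it strictly the largest. Suppose $v$ is positive and its $i$-th entry is strictly the largest. The \emph{descendants} of $v$ are its images under the reduced words in $S_1,\dots,S_4$ in which the first letter applied is not $S_i$. They are positive, and the position of the largest entry reveals the last letter applied. So distinct words give distinct descendants.

\emph{Step 1: $\cO$ contains a positive quadruple.} Take $(a,g)\in\cC$ with $a>|k|$, so that $g$ is definite. Suppose that $g$ is negative definite. After any word in $S_2,S_3,S_4$, the last three entries are below $-a$. Applying $S_1$ then gives the negative of a positive quadruple whose first entry is strictly the largest, and continuing the reduced word keeps all entries negative. Thus $\cK$ is bounded above by $a$, contrary to assumption. So $g$ is positive definite. Some equivalent form exceeds $a$ at $(1,0)$, $(0,1)$ and $(1,1)$, and it gives a positive quadruple.

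\emph{Step 2: counting descendants.} Passing to a descendant and permuting, we get a positive $v\in\cO$ with distinct entries, the last being the largest. All its descendants have distinct entries. The descendants of $v_0=(2,3,6,23)$ correspond to the circles in the triangle bounded by tangent circles of curvatures $2,3,6$, and the largest entry is the curvature of the circle. For a large constant $C$, the quadruple $Cv_0-v$ is positive and its last entry is strictly the largest. Its descendants are therefore positive. By linearity, each descendant of $v$ is at most $C$ times the corresponding descendant of $v_0$. So $v$ has $\gg X^{\delta-\ve}$ descendants with entries at most $X$.

\emph{Step 3: condition {\rm(B1)}.} Let $v_*\in\cO$ correspond to $T_{(0,1)}(a_*,g_*)$. For each class modulo $W$ that meets $\cO$, fix an element of $\Gamma$ carrying it to the class of $v_*$. These finitely many elements send a descendant with a long enough word to a permutation of a descendant. We obtain $\gg X^{\delta-\ve}$ quadruples $(x_0,x_1,c,d)\in\cO$ congruent to $v_*$ modulo $W$, with distinct positive entries of size $O(X)$.

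\emph{Step 4: condition {\rm(B3)}.} For every $j\in\Z$, the orbit contains $(x_j,x_{j+1},c,d)$, where
$$x_j=x_0+(x_1-x_0)j+(c+d)j(j-1).$$
This quadruple is congruent to $v_*$ if $W\mid j$. Its pair $(b,f)$ has $b=x_j$ and
$$f_1=x_0+x_1+2(x_1-x_0)j+2(c+d)j^2,\qquad f_2=d-c-f_1.$$
If a large prime divides $d-c$, then $f_1$ is a nonzero polynomial in $j$ modulo that prime, because $\cO$ is primitive. By \eqref{legendre}, we can find $j\ne0$ with $W\mid j$, $(x_1-x_0)j\ge0$ and $|j|\ll X^\ve$ for which (B3) holds. As $|j|\ge2$, all entries of the new quadruple lie in $[1,3b]$, and $b\ll X^{1+2\ve}$. The old quadruple is determined by the new one and $j$, so there are $\gg X^{\delta-2\ve}$ new quadruples. We discard the $O(1)$ of them with $b\le|k|$.

For those that remain, $f(1,0)$ and $f(0,1)$ are at most $4b$, while $|\operatorname{disc}f|\asymp b^2$. By Lemma \ref{ellipse}, each equivalence class contains $O(1)$ of them. We keep one from each class and take $X=B^{1-3\ve}$. Since $\delta>13/10$, this proves the lemma.
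\end{proof}

Given $(b,f,\ell)$ and a large prime $p$, let $\Xi_p$ be the set of $t$ modulo $p$ such that $p$ divides both $t$ and $\ell$, or both $f(t,\ell)$ and $4b^2-k$. These are the classes excluded from $\cT$.

\begin{lemma}\label{family}
The ensemble has the following properties.
\begin{enumerate}
\item[(i)] For large $p$, the map $t\mapsto a=f(t,\ell)-b$ is at most two-to-one modulo $p$, and $|\Xi_p|\le3$. If $t\notin\Xi_p$, then $g\not\equiv0\pmod p$.
\item[(ii)] We have $|\cT|\gg UN^{-\ve}$ and $A/|\fF|\ll N^\ve/U$. If $m$ is good, a class modulo $m$ that avoids $\Xi_p$ for all $p\mid m$ contains a proportion
$$\prod_{p\mid m}\frac1{p-|\Xi_p|}+O\Big(\frac{N^\ve}U\Big)$$
of $\cT$.
\item[(iii)] For $\vp\in\fF$, the form $g$ is positive definite and $|k|<a\le A$. Each equivalence class of pairs $(a,g)$ arises from $O(1)$ elements of $\fF$.
\end{enumerate}
\end{lemma}
\begin{proof}
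If $p\mid f_1$, then $p\nmid f_2\ell$. So $f(t,\ell)$ is a nonconstant polynomial in $t$ modulo $p$, which gives the first two claims of (i). If $g\equiv0\pmod p$, then \eqref{move} shows that $f(u)\equiv0$ and that $f$ is degenerate modulo $p$. Hence $t\in\Xi_p$.

The set $\Xi_p$ is empty unless $p\mid\ell(4b^2-k)$. By \eqref{legendre}, a class as in (ii) contains
$$\frac U{Wm}\prod_{p\nmid m}\Big(1-\frac{|\Xi_p|}p\Big)+O(N^\ve)$$
elements of $\cT$. Comparing with the case $m=1$ gives the claims about $\cT$. In the same way there are $\gg UN^{-\ve}$ choices of $\ell$. So $|\fF|\gg B^{13/10}U^2N^{-\ve}$, and \eqref{param} completes (ii).

By (B2), $f$ is positive definite and $f_3>b$. Since $f_2t\ge0$, we have $4b\le f_3\ell^2\le f(u)\le7BU^2$. Thus $b<a\le A$, and $g$ is positive definite by \eqref{move}. Now fix a pair $(a,g_0)$, and suppose that $\vp=(b,f,u)$ gives $(a,g)$ with $g\circ\gamma=g_0$. The primitive vector $u_0=\gamma^{-1}u$ satisfies $g_0(u_0)=a+b\le2a\ll\sqrt\Delta$. By Lemma \ref{ellipse}, it has $O(1)$ possible values. For each of them, $T_{u_0}(a,g_0)=(b,f\circ\gamma)$ determines the element $(b,f)$ of $\cB$. It also determines $\gamma$, and hence $u$, up to an automorph of $f$.
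\end{proof}

The last lemma of this section describes a theta series near a rational point, uniformly in the form. For any positive definite integral form $g$, primitive or not, put
$$\Theta_g(z)=\sum_{y\in\Z^2}e(g(y)z),\qquad G_g(r,\xi;q)=\frac1{q^2}\sum_{y\bmod q}e\Big(\frac{rg(y)+\xi\cdot y}q\Big),\qquad g^*(\xi)=g(\xi_2,-\xi_1).$$
For $\operatorname{Im}\zeta>0$, Poisson summation in each residue class modulo $q$ gives
\begin{equation}\label{poisson}
\Theta_g\Big(\frac rq+\zeta\Big)=\frac i{\zeta\sqrt\Delta}\sum_{\xi\in\Z^2}G_g(r,\xi;q)\,e\Big(-\frac{g^*(\xi)}{\Delta q^2\zeta}\Big).
\end{equation}
The last exponential has absolute value $\exp(-2\pi g^*(\xi)/(\Delta\vartheta))$, where $\vartheta=q^2|\zeta|^2/\operatorname{Im}\zeta$.

\begin{lemma}\label{theta}
Let $\cG_g(\xi;q)=\max_{(r,q)=1}|G_g(r,\xi;q)|$. For $0<\vartheta\le2$ we have, with an absolute implied constant,
$$\frac{\cG_g(0;q)}{\sqrt\Delta}\le\frac1q,\qquad\sum_{\xi\ne0}\frac{\cG_g(\xi;q)}{\sqrt\Delta}\exp\Big(-\frac{2\pi g^*(\xi)}{\Delta\vartheta}\Big)\ll\frac{\sqrt\vartheta}q.$$
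\end{lemma}
\begin{proof}
Let $\Lambda=H\Z^2+q\Z^2$, and let $\kappa$ be its index in $\Z^2$. Then $\kappa$ divides both $\Delta$ and $q^2$. The kernel $V$ of $H$ modulo $q$ has $\kappa$ elements, and its annihilator is $\Lambda$. Expanding the square gives
$$|G_g(r,\xi;q)|^2=\frac1{q^2}\sum_{y\in V}e\Big(\frac{rg(y)+\xi\cdot y}q\Big).$$
The summand is a character of $V$ whose square is $e(2\xi\cdot y/q)$. So $\cG_g(\xi;q)\le\sqrt\kappa/q$, and $\cG_g(\xi;q)=0$ unless $2\xi\in\Lambda$. This proves the first bound.

For a point of $\Lambda$ we have
$$2g^*(Hx+qy)=2\Delta g(x)+2q\Delta\,x\cdot y+2q^2g^*(y)\equiv0\pmod\kappa.$$
Thus $g^*$ has minimum at least $\kappa/2$ on $\Lambda$, where its discriminant is $-\kappa^2\Delta$. By Lemma \ref{ellipse} and partial summation, the sum of the exponentials over $\xi\ne0$ with $2\xi\in\Lambda$ is
$$\ll\frac{\vartheta\sqrt\Delta}\kappa+\sqrt{\frac{\Delta\vartheta}\kappa}\ll\sqrt{\frac{\Delta\vartheta}\kappa}.$$
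This proves the second bound.
\end{proof}

\section{Major Arc Analysis}\label{major}

The goal of this section is the lower bound for $\cM(n)$ in Proposition \ref{majorprop}. We first show that a truncated Euler product with factors $1+O(1/p)$ of mean one is rarely small. The idea is to compare it with the square of a short sum that has a short approximate inverse.

\begin{lemma}\label{positive}
For each large prime $p$, let $\alpha_p:\Z/p\Z\to\mathbb R$ have mean zero and satisfy $|\alpha_p|\le20/p$. Then there is a function $J\ge0$ such that
$$\sideset{}{^\flat}\sum_{m\le Q}\prod_{p\mid m}\alpha_p(n)\ge\frac{c_0}{(\log Q)^{40}}-J(n),\qquad\sum_{1\le n\le N}J(n)^2\ll\frac{N^{1+\ve}}Q.$$
Here $c_0>0$ and the implied constant do not depend on the $\alpha_p$.
\end{lemma}
\begin{proof}
In this proof, $m$, $m'$ and $l$ run over the integers with no small prime factor. Extend $\alpha_p(n)$ to a completely multiplicative function $m\mapsto\alpha_m(n)$. Let $b_\pm$ be the multiplicative functions with $b_\pm(p^j)=\binom{\pm1/2}j$. Then $|b_\pm|\le1$, $b_+*b_+=\mu^2$, and $b_+*b_-$ is the unit for Dirichlet convolution. Put
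$$P_\pm(n)=\sum_{m\le Q}b_\pm(m)\alpha_m(n).$$
If $\mathfrak S(n)$ denotes the sum in the lemma, then
$$P_+^2=\mathfrak S+J_1,\qquad P_+P_-=1+J_2,$$
where each $J_i(n)$ has the form $\sum_{Q<m\le Q^2}\gamma_m\alpha_m(n)$, with $|\gamma_m|\le\tau(m)$ and $\gamma_m$ independent of $n$. Moreover
$$|P_-|\le D:=\prod_{500<p\le Q}\Big(1-\frac{20}p\Big)^{-1}\ll(\log Q)^{20}.$$
It follows that
$$\mathfrak S\ge\frac{(1+J_2)^2}{D^2}-|J_1|\ge\frac1{D^2}-J,\qquad J:=|J_1|+2|J_2| .$$

It remains to bound the mean square of $J_i$. The product $\alpha_m\alpha_{m'}=\alpha_{mm'}$ is periodic modulo the radical of $mm'$ and is bounded by $20^{\Omega(mm')}/(mm')$. Its mean is zero unless $mm'$ is squarefull. An incomplete period contributes at most $20^{\omega(mm')}$. Hence
$$\sum_{1\le n\le N}J_i(n)^2\ll N\sum_{\substack{l>Q^2\\ l\text{ squarefull}}}\frac{\tau_4(l)20^{\Omega(l)}}l+Q^{4+\ve}.$$
By Rankin's trick, the sum over $l$ is at most
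$$Q^{-1+2\ve}\prod_{p>500}\Big(1+\sum_{j\ge2}\tau_4(p^j)\Big(\frac{20}{p^{1/2+\ve}}\Big)^j\Big),$$
and the product converges because $20<\sqrt{500}$. Since $Q^5\le N$, the lemma follows.
\end{proof}

\begin{proposition}\label{majorprop}
For all but $O(N^{1+\ve}/Q)$ of the integers $1\le n\le N$ with $\rho_W(n)>0$, we have
$$\cM(n)\gg(\log N)^{-40}.$$
\end{proposition}
\begin{proof}
The average over $\fF$ is a convex combination of averages over the sets $\cT(b,f,\ell)$. Fix one such set. For large $p$, the number $\rho_p(a,g;n)$ depends on $t$ only modulo $p$. The prime $p$ divides $(4a^2-k)(n+a)$ for at most three classes of $a$, and so for at most six classes of $t$. By Lemma \ref{density}(ii),
\begin{equation}\label{fourteen}
\sum_{\substack{t\bmod p\\ t\notin\Xi_p}}|\rho_p(a,g;n)-1|\le p\cdot\frac2p+6\cdot2=14 .
\end{equation}
Let $\alpha_p(n)$ be the average of $\rho_p(a,g;n)-1$ over the classes $t\notin\Xi_p$. It has mean zero in $n$, and $|\alpha_p|\le14/(p-3)\le20/p$. By Lemma \ref{family}(ii) and \eqref{fourteen},
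$$\sideset{}{^\flat}\sum_{m\le Q}\E_{t\in\cT}\,\psi_{\vp,m}(n)=\sideset{}{^\flat}\sum_{m\le Q}\prod_{p\mid m}\alpha_p(n)+O\Big(\frac{N^\ve}U\sum_{m\le Q}14^{\omega(m)}\Big).$$
The error is $O(QN^\ve/U)$, which is a negative power of $N$. We apply Lemma \ref{positive} and average over $(b,f,\ell)$. This gives
$$\cM(n)\ge\rho_W(n)\Big(\frac{c_0}{2(\log Q)^{40}}-\overline J(n)\Big),$$
where $\overline J$ is a convex combination of the functions $J$. In particular $\sum_{n\le N}\overline J(n)^2\ll N^{1+\ve}/Q$. The function $\rho_W$ takes finitely many values, so Chebyshev's inequality finishes the proof.
\end{proof}

\section{Minor Arc Analysis}\label{minor}

The error term is controlled in mean square.

\begin{proposition}\label{minorprop}
We have
$$I:=\sum_{n>-A}|\cE(n)|^2e^{-4\pi n/N}\ll\frac{N^{1+\ve}}Q.$$
\end{proposition}

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the $\ell^2$ inner product and norm on the set of $x\in\mathbb Q/\Z$ with denominator at most $\sqrt N$. This set contains $\fM$. Put
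$$K(\vp,\vp')=\int_0^1\Phi_\vp\Big(\theta+\frac iN\Big)\overline{\Phi_{\vp'}\Big(\theta+\frac iN\Big)}\,d\theta .$$
We shall bound $I$ in terms of the four quantities
\begin{align*}
I_1&=N\max_\vp\|\tilde c_\vp-c_\vp\|^2,\\
I_2&=N\|c-c\one_\fM\|^2,\\
I_3&=\E_{\vp,\vp'}\one\{a=a'\}K(\vp,\vp'),\\
I_4&=\E_{\vp,\vp'}\one\{a\ne a'\}\Big|K(\vp,\vp')-\frac N{4\pi}\langle\tilde c_\vp,\tilde c_{\vp'}\rangle\Big|.
\end{align*}

We expand the square in $I$. The quantity $\E_{\vp,\vp'}\one\{a=a'\}\langle\tilde c_\vp,\tilde c_{\vp'}\rangle$ is a sum of squared norms, so it is nonnegative. Parseval's identity therefore gives
\begin{equation}\label{t1}
\sum_{n>-A}\widetilde R(n)^2e^{-4\pi n/N}=\E_{\vp,\vp'}K(\vp,\vp')\le\frac N{4\pi}\|\tilde c\|^2+I_3+I_4.
\end{equation}

For $L$ in \eqref{lattices}, let $g_L$ be the restriction of $g$ to $L$, written in a basis of $L$. Its discriminant is $-\Delta_L$, where $\Delta_L=\Delta[\Z^2:L]^2$. From the definitions,
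\begin{equation}\label{expand}
\Phi_\vp(z)=w_\vp\,e(-az)\sum_L\pm\Theta_{g_L}(z),\qquad\tilde c_\vp\Big(\frac rq\Big)=2\pi w_\vp\,e\Big(-\frac{ar}q\Big)\sum_L\pm\frac{G_{g_L}(r,0;q)}{\sqrt{\Delta_L}}.
\end{equation}
Let $x\in\fM$, and apply \eqref{poisson} with $\zeta=2i/N$. By Lemma \ref{theta}, the terms $\xi\ne0$ contribute $O(\sqrt N)$ to each theta series. Since $e^{4\pi a/N}=1+O(A/N)$ and $\tilde c_\vp(x)\ll N^\ve$, we get
$$\Phi\Big(x+\frac{2i}N\Big)=\frac N{4\pi}\tilde c(x)+O(AUN^{1/2+\ve}).$$
As $|c(x)|\le1$, the cross term is
\begin{equation}\label{t2}
\sum_{n>-A}\widetilde R(n)\overline{\cM(n)}e^{-4\pi n/N}=\sum_{x\in\fM}\overline{c(x)}\,\Phi\Big(x+\frac{2i}N\Big)=\frac N{4\pi}\langle\tilde c,c\one_\fM\rangle+O(Q^2AUN^{1/2+\ve}).
\end{equation}

Distinct points of $\fM$ are $\gg Q^{-2}$ apart. Summing geometric series gives
\begin{equation}\label{t3}
\sum_{n>-A}|\cM(n)|^2e^{-4\pi n/N}=\frac N{4\pi}\|c\one_\fM\|^2+O(AQ^2+Q^6).
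\end{equation}

The errors in \eqref{t2} and \eqref{t3} are $O(N/U)$. The main terms of \eqref{t1}, \eqref{t2} and \eqref{t3} combine to $\frac N{4\pi}\|\tilde c-c\one_\fM\|^2$, which is $O(I_1+I_2)$. Hence
\begin{equation}\label{four}
I\ll I_1+I_2+I_3+I_4+N/U.
\end{equation}

\section{Estimates for $I_1$ and $I_2$}

We start with $I_1$. M\"obius inversion gives
$$c_\vp(x)-\tilde c_\vp(x)=\frac1{\fv_\vp}\sum_{\substack{d>U\\(d,W\Delta)=1}}\mu(d)\int_{\cY'_\vp\cap d\Zh^2}e\big((g(y)-a)x\big)\,dy.$$
Write $x=x_1+x_2$, where the denominator of $x_1$ divides a power of $W\Delta$, and the denominator $q$ of $x_2$ is prime to $W\Delta$. The integral factors accordingly. The primes dividing $W\Delta$ contribute at most $|c_\vp(x_1)|$. At the other primes $g$ is unimodular, and they contribute a Gauss sum of absolute value $d^{-2}(q,d^2)/q$. By Parseval's identity and Lemma \ref{density},
$$\sum_{x_1}|c_\vp(x_1)|^2=\prod_{p\mid W\Delta}\int_{\Z_p}\rho_p(a,g;n)^2\,dn\ll3^{\omega(\Delta)}.$$
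Therefore
$$\|\tilde c_\vp-c_\vp\|^2\ll N^\ve\sum_{d,d'>U}\frac1{(dd')^2}\sum_{q\le\sqrt N}\frac{(q,d^2)(q,d'^2)}q\ll N^\ve\sum_{d,d'>U}\frac{(d,d')^2}{(dd')^{2-\ve}}.$$
In the last sum, the terms with $(d,d')=h$ contribute $O(\max(h,U)^{-2+2\ve})$. Summing over $h$, we obtain
\begin{equation}\label{I1}
I_1\ll N^{1+\ve}/U.
\end{equation}

For $I_2$, identity \eqref{inversion} and Parseval's identity give
$$\frac{I_2}N\ll\E_{\vp,\vp'}\sideset{}{^\flat}\sum_{Q<m\le\sqrt N}\E_{n\bmod m}|\psi_{\vp,m}(n)\psi_{\vp',m}(n)|.$$
Put $Z=\Delta\Delta'(a-a')$. The average of $(p,\Delta(n+a))\,(p,\Delta'(n+a'))$ over $n$ modulo $p$ is at most $3$ if $p\nmid Z$. It is $p^2$ if $p$ divides both $\Delta$ and $\Delta'$, and it is at most $3p$ in the remaining cases. By Lemma \ref{density}(ii),
\begin{equation}\label{psi}
\E_{n\bmod m}|\psi_{\vp,m}(n)\psi_{\vp',m}(n)|\ll N^\ve\,\frac{(m,Z)\,(m,\Delta,\Delta')}{m^2}.
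\end{equation}

Suppose first that $a=a'$. Then the right side of \eqref{psi} is $N^\ve(m,\Delta)/m$, and its sum over all $m\le\sqrt N$ is $O(N^\ve)$. Taking $\vp=\vp'$ and using \eqref{I1}, we record for later use that
\begin{equation}\label{normc}
\|\tilde c_\vp\|^2\ll N^\ve .
\end{equation}
Each set $\cT$ has at most two elements giving a prescribed value of $a'$. So the terms with $a=a'$ contribute $O(N^\ve/U)$ to $I_2/N$.

Now suppose that $a\ne a'$, so that $Z$ has $O(N^\ve)$ divisors. Group the $m$ according to $h=(m,Z)$, and put $d=(h,\Delta,\Delta')=(m,\Delta,\Delta')$. We have
$$hd\sum_{m>Q,\ h\mid m}\frac1{m^2}\ll\frac d{\max(h,Q)}\le\frac d{\max(d,Q)}.$$
For good $d$, the condition $d\mid\Delta'$ puts the variable $t$ of $\vp'$ in at most $4^{\omega(d)}$ classes modulo $d$. By Lemma \ref{family}(ii), the terms with $a\ne a'$ contribute
$$\ll N^\ve\,\E_\vp\sideset{}{^\flat}\sum_{d\mid\Delta}\frac d{\max(d,Q)}\Big(\frac1d+\frac1U\Big)\ll\frac{N^\ve}Q .$$
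We conclude that
\begin{equation}\label{I2}
I_2\ll N^{1+\ve}/Q.
\end{equation}

\section{Estimate for $I_3$}

Here we use the classical fact that an integer has few representations by all the classes of one discriminant together. We claim that, for any fixed value of $a$ and any $m\ge1$,
\begin{equation}\label{reps}
\sum_{\vp\text{ with this }a}\ \sum_{g(y)=m}|\lambda_\vp(y)|\ll m^\ve .
\end{equation}
If $\lambda_\vp(y)\ne0$, then $y=dy_0$ with $y_0\in\Z^2\cap\cY_\vp$, $d^2\mid m$ and $|\lambda_\vp(y)|\le\tau(d)$. So it suffices to show that there are $O(m^\ve)$ choices of $\vp$ with this $a$ and of $y\in\Z^2\cap\cY_\vp$ with $g(y)=m$.

For such a choice, take $\gamma\in\mathrm{SL}_2(\Z)$ with first column $y$ such that $g\circ\gamma=[m,h,*]$ with $0\le h<2m$. Then $h^2\equiv-\Delta\pmod{4m}$. The vector $(2m,h)$ equals $\gamma^tHy$, so it is not divisible by $p^{s_p+1}$ for any $p$. Let $p^j$ exactly divide $2m$, with $j\ge1$. If $p$ is large, then $p\nmid h$, and there are at most two possibilities for $h$ modulo $p^j$. If $p$ is small and $j>s_p$, then $p^{s_p+1}\nmid h$, so $h$ is determined up to sign modulo $p^{j-s_p-1}$. If $p$ is small and $j\le s_p$, there are trivially $O(1)$ possibilities.

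Hence there are $O(2^{\omega(m)})$ values of $h$. Each of them determines the class of $(a,g)$, and so leaves $O(1)$ choices of $\vp$ by Lemma \ref{family}(iii). It then determines $y$ up to an automorph of $g$. This proves \eqref{reps}.

By Parseval's identity,
$$I_3=\sum_a\sum_{m\ge1}e^{-4\pi(m-a)/N}\Big|\frac1{|\fF|}\sum_{\vp\text{ with this }a}w_\vp\sum_{g(y)=m}\lambda_\vp(y)\Big|^2 .$$
We bound one factor of the square by \eqref{reps} and sum the other by Lemma \ref{ellipse}. This gives
$$I_3\ll\frac{AN^\ve}{|\fF|}\,\E_\vp\,w_\vp\sum_{y\ne0}g(y)^\ve e^{-4\pi g(y)/N}\ll\frac{AN^\ve}{|\fF|}\big(N+A\sqrt N\big).$$
By Lemma \ref{family}(ii),
\begin{equation}\label{I3}
I_3\ll N^{1+\ve}/U.
\end{equation}

\section{Estimate for $I_4$}\label{secI4}

We use Kloosterman's refinement \cite{Kl} (see also \cite[Chapter 20]{IK}), together with Weil's bound \cite[Corollary 11.12]{IK}
\begin{equation}\label{weil}
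\Big|\sideset{}{'}\sum_{r\bmod q}e\Big(\frac{hr+l\bar r}q\Big)\Big|\le\tau(q)\,(h,l,q)^{1/2}q^{1/2}.
\end{equation}
The prime restricts the sum to $(r,q)=1$, and $r\bar r\equiv1\pmod q$. Because of Lemma \ref{theta}, the resulting error term does not grow with the discriminants.

\begin{lemma}\label{kloos}
Let $g,g'$ be any positive definite integral forms of discriminants $-\Delta,-\Delta'$, and let $h\ne0$ be an integer. Suppose that $\Delta,\Delta',|h|\le N^{C}$. Then
\begin{multline*}
\int_0^1\Theta_g\Big(\theta+\frac iN\Big)\overline{\Theta_{g'}\Big(\theta+\frac iN\Big)}e(-h\theta)\,d\theta\\
=\frac{\pi Ne^{-2\pi|h|/N}}{\sqrt{\Delta\Delta'}}\sum_{q\le\sqrt N}\ \sideset{}{'}\sum_{r\bmod q}G_g(r,0;q)\overline{G_{g'}(r,0;q)}\,e\Big(-\frac{hr}q\Big)+O_{C,\ve}(N^{3/4+\ve}).
\end{multline*}
\end{lemma}
\begin{proof}
Write $q=q_1q_2$, where $q_1$ divides a power of $2\Delta\Delta'$ and $(q_2,2\Delta\Delta')=1$. By the Chinese remainder theorem, $G_g(r,\xi;q)$ is the product of a factor depending on $r$ modulo $q_1$ and a Gauss sum modulo $q_2$. On completing the square, the latter equals $\big(\frac{-\Delta}{q_2}\big)q_2^{-1}e(l\bar r/q_2)$, with $l$ independent of $r$. The same holds for $g'$.

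Let $\mathcal I$ be an interval of residues modulo $q$. We detect the condition $\bar r\in\mathcal I$ by additive characters, at the cost of a factor $O(\log 2q)$. We then sum trivially modulo $q_1$ and use \eqref{weil} modulo $q_2$. For $q\le\sqrt N$ this gives
\begin{equation}\label{incomplete}
\sideset{}{'}\sum_{\substack{r\bmod q\\ \bar r\in\mathcal I}}G_g(r,\xi;q)\overline{G_{g'}(r,\xi';q)}\,e\Big(-\frac{hr}q\Big)\ll N^\ve K_q\,\cG_g(\xi;q)\,\cG_{g'}(\xi';q),
\end{equation}
where $K_q=q_1q_2^{1/2}(h,q_2)^{1/2}$.

Take the Farey dissection of order $P=\lfloor\sqrt N\rfloor$. The arc around $r/q$ consists of the points $r/q+\beta$ with
$$-\frac1{qq'}\le\beta<\frac1{qq''},\qquad P<q',q''\le P+q,\qquad q'\equiv\bar r,\quad q''\equiv-\bar r\pmod q.$$
For fixed $q$ and $\beta$, the point $r/q+\beta$ therefore lies on this arc exactly when $\bar r$ lies in a certain interval $\mathcal I(q,\beta)$. This interval is empty if $|\beta|>1/(q\sqrt N)$, and it contains every residue if $|\beta|<1/(2q\sqrt N)$.

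On each arc we insert \eqref{poisson} for both theta series, with $\zeta=\beta+i/N$. Here $\vartheta=q^2N|\zeta|^2\le2$. By \eqref{incomplete} and Lemma \ref{theta}, the terms with a given $q$ and $(\xi,\xi')\ne(0,0)$ contribute
$$\ll\frac{N^\ve K_q}{q^2}\int_{|\beta|\le1/(q\sqrt N)}\frac{\sqrt\vartheta}{|\zeta|^2}\,d\beta\ll\frac{N^{1/2+\ve}K_q}q .$$
In the term $\xi=\xi'=0$ we extend the integral over $\beta$ to $\mathbb R$. Since
$$\int_{\mathbb R}\frac{e(-h\beta)}{|\zeta|^2}\,d\beta=\pi Ne^{-2\pi|h|/N},$$
this produces the stated main term. By \eqref{incomplete} for the complement of $\mathcal I(q,\beta)$, the extension costs
$$\ll\frac{N^\ve K_q}{q^2}\int_{|\beta|\ge1/(2q\sqrt N)}\frac{d\beta}{\beta^2}\ll\frac{N^{1/2+\ve}K_q}q .$$
Finally, there are $O(N^\ve)$ values of $q_1\le\sqrt N$, so
$$\sum_{q\le\sqrt N}\frac{K_q}q\ll N^\ve\sum_{q_2\le\sqrt N}\frac{(h,q_2)^{1/2}}{q_2^{1/2}}\ll N^{1/4+\ve}.$$
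This proves the lemma.
\end{proof}

Now let $\vp,\vp'\in\fF$ with $a\ne a'$. We insert \eqref{expand} into $K(\vp,\vp')$ and apply Lemma \ref{kloos}, with $h=a-a'$, to each of the $O(U^2N^\ve)$ pairs of lattices. The result is
$$K(\vp,\vp')=\frac N{4\pi}\,e^{2\pi(a+a'-|a-a'|)/N}\langle\tilde c_\vp,\tilde c_{\vp'}\rangle+O(A^2U^2N^{3/4+\ve}).$$
The exponential factor is $1+O(A/N)$. By \eqref{normc}, removing it costs $O(AN^\ve)$. So \eqref{param} gives
\begin{equation}\label{I4}
I_4\ll N^{1+\ve}/U.
\end{equation}

\section{Proof of the Main Theorem}\label{secmain}

Proposition \ref{minorprop} follows from \eqref{four}, \eqref{I1}, \eqref{I2}, \eqref{I3} and \eqref{I4}, since $Q\le U$.

Next we compare $R$ with $\widetilde R$. For nonzero $y\in\Z^2$, the difference $|\one_{\cY_\vp}(y)-\lambda_\vp(y)|$ is at most the number of $d>U$ dividing $y$. By Lemma \ref{ellipse},
\begin{equation}\label{trunc}
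\sum_{1\le n\le N}|R(n)-\widetilde R(n)|\ll\E_\vp\,w_\vp\sum_{U<d\le\sqrt{2N}}\Big(\frac N{d^2\sqrt\Delta}+\frac{\sqrt N}d\Big)\ll\frac{N^{1+\ve}}U .
\end{equation}

Suppose that $1\le n\le N$, $\rho_W(n)>0$ and $n\notin\cK$. Then $R(n)=0$. Unless $n$ is one of the exceptions in Proposition \ref{majorprop}, we have
$$|R(n)-\widetilde R(n)|+|\cE(n)|\ge\cM(n)\gg(\log N)^{-40}.$$
By \eqref{trunc} and Proposition \ref{minorprop}, and because $\eta>1/55$,
\begin{equation}\label{final}
\#\{1\le n\le N:\ \rho_W(n)>0,\ n\notin\cK\}\ll N^{1-\eta+\ve}\ll N^{1-\frac1{55}}.
\end{equation}
Summing over the local data of Lemma \ref{cover} gives the bound in Theorem \ref{main}.

Let $\mathcal U\subset\Zh$ be the union of the sets $\{\rho_W>0\}$ for these data. It is a finite union of residue classes, and it contains $\overline\cK$. By \eqref{final}, every residue class contained in $\mathcal U$ contains a curvature. Hence $\overline\cK=\mathcal U$. By Lemma \ref{twothree}, this set is a union of classes to a modulus $2^i3^j$. Since $\cA=\Z\cap\overline\cK$, the proof is complete.\qed

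\section{Proof of Theorem \ref{false}}\label{secfalse}

The generating quadruple corresponds to the pair $(-r,[1,0,r^2-1])$. So its orbit is primitive, its curvatures are unbounded above, and $k=4$.

\subsection{Odd integers are admissible}

Let $n$ be odd, and take a pair $(a,g)$ obtained from the generating quadruple with $a=r^2+r$ in the first position. Then $a\equiv6\pmod{24}$, and $g$ has discriminant $4(1-a^2)$.

This discriminant is the square of a unit in $\Z_3$. So $g$ is equivalent to $y_1y_2$ over $\Z_3$, and it primitively represents $n+a$. Over $\Z_2$, the form $g$ takes the odd value $a+r+1$, so it is equivalent to a unit multiple of $y_1^2+(a^2-1)y_2^2$. As $a^2-1\equiv3\pmod 8$, the latter form takes values in all four odd classes modulo $8$. Hence $g$ represents every unit of $\Z_2$, including $n+a$.

Thus some element of $\overline\cK$ agrees with $n$ at $2$ and $3$. By Lemma \ref{twothree}, $n$ is admissible.

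\subsection{The reciprocity obstruction}

Let $(\cdot,\cdot)_p$ be the Hilbert symbol. For integers $a\ne-1$ and $m\ne0$, put
$$\chi(a,m)=\prod_{\substack{p\mid a+1\\ p\text{ odd}}}\big(m,\,2(a+1)\big)_p .$$

\begin{lemma}\label{recip}
\begin{enumerate}
\item[(i)] If $(a,g)\in\cC$ and $a\ne\pm1$, then $\chi(a,m)$ is the same for all nonzero values $m$ of $g$.
\item[(ii)] If $a,b\ne-1$ are two entries of a quadruple in $\cO$ and $m=a+b>0$, then
$$\chi(a,m)\chi(b,m)=\big(m,(a+1)(b+1)\big)_2 .$$
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $p$ is odd and $p\mid a+1$, then $(1-a)/2\equiv1\pmod p$. So $(m,2(a+1))_p=(m,1-a^2)_p$. The product of two values of $g$ is a norm from $\mathbb Q(\sqrt{1-a^2})$, so this symbol does not depend on $m$.

(ii) Let $p$ be odd, and write
$$\big(m,(a+1)(b+1)\big)_p=\big(m,2(a+1)\big)_p\,\big(m,2(b+1)\big)_p .$$
We claim that this equals the factor at $p$ of $\chi(a,m)\chi(b,m)$. This is clear if $p$ divides both $a+1$ and $b+1$.

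Suppose that $p$ divides $a+1$ but not $b+1$. We need $(m,2(b+1))_p=1$. If $p\nmid m$, both arguments are units. If $p\mid m$, then $b\equiv-a\equiv1$ and $2(b+1)\equiv4\pmod p$. In both cases the symbol is $1$. The case with $a$ and $b$ interchanged is the same.

Suppose that $p$ divides neither $a+1$ nor $b+1$. We need the left side to be $1$, which is clear if $p\nmid m$. If $p\mid m$, then $(a+1)(b+1)\equiv1-a^2\pmod p$. This is a square modulo $p$, because $4(1-a^2)$ is the discriminant of a form with first coefficient $m$.

This proves the claim. Since $m>0$, the symbol at the real place is trivial, and (ii) follows from Hilbert's product formula.
\end{proof}

The generating quadruple $(a,b,c,d)$ satisfies
$$a\equiv d\equiv6\pmod8,\qquad b\equiv3\pmod4,\qquad c\equiv1\pmod4,$$
and each $S_i$ preserves these congruences. So every quadruple in $\cO$ has exactly two even entries, both congruent to $6$ modulo $8$. Moving an entry to the first position attaches to it a form, well defined up to equivalence. For an even entry $a$ this form is definite, since $|a|\ge2$. Call the even entry $a$ \emph{neutral} if its form is positive definite and $\chi(a,m)=1$ for the nonzero values $m$ of that form.

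We claim that all even entries are neutral. The entry $-r$ of the generating quadruple is neutral, since its form takes the value $1$. Suppose that $a$ and $d$ are the even entries of a quadruple and that $a$ is neutral. The number $m=a+d$ is a value of both forms at primitive vectors. So $m>0$, and the form of $d$ is positive definite. Since $(a+1)(d+1)\equiv1\pmod8$, Lemma \ref{recip} shows that $d$ is neutral. Finally, each $S_i$ keeps at least one even entry and replaces its form by an equivalent one. The claim follows by induction on word length.

Suppose now that $b=2x^2-1$, with $x\ge1$, is an entry of a quadruple in $\cO$. Let $a$ be an even entry of that quadruple, and put $m=a+b$. Then $m>0$ and $\chi(a,m)=1$. Also $\chi(b,m)=1$, because $2(b+1)=(2x)^2$. As $-(a+1)$ is a square in $\Z_2$, Lemma \ref{recip}(ii) gives
$$1=\big(m,\,2x^2(a+1)\big)_2=(m,-2)_2 .$$
For odd $m$, this means that $m\equiv1$ or $3\pmod 8$. But $m\equiv2x^2+5\pmod8$, which is $5$ or $7$. This contradiction proves Theorem \ref{false}.\qed

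\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, \emph{Integral Apollonian circle packings and prime curvatures}, J. Anal. Math. \textbf{118} (2012), 221--249.

\bibitem{BF} J. Bourgain and E. Fuchs, \emph{A proof of the positive density conjecture for integer Apollonian circle packings}, J. Amer. Math. Soc. \textbf{24} (2011), 945--967.

\bibitem{BK} J. Bourgain and A. Kontorovich, \emph{On the local-global conjecture for integral Apollonian gaskets}, with an appendix by P. P. Varj\'u, Invent. Math. \textbf{196} (2014), 589--650.

\bibitem{Bo1} D. W. Boyd, \emph{Improved bounds for the disk-packing constant}, Aequationes Math. \textbf{9} (1973), 99--106.

\bibitem{Bo2} D. W. Boyd, \emph{The sequence of radii of the Apollonian packing}, Math. Comp. \textbf{39} (1982), 249--254.

\bibitem{EL} N. Eriksson and J. C. Lagarias, \emph{Apollonian circle packings: number theory II. Spherical and hyperbolic packings}, Ramanujan J. \textbf{14} (2007), 437--469.

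\bibitem{Fu} E. Fuchs, \emph{Strong approximation in the Apollonian group}, J. Number Theory \textbf{131} (2011), 2282--2302.

\bibitem{FSZ} E. Fuchs, K. E. Stange and X. Zhang, \emph{Local-global principles in circle packings}, Compos. Math. \textbf{155} (2019), 1118--1170.

\bibitem{GS} A. Ghosh and P. Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. \textbf{229} (2022), 689--749.

\bibitem{GLMWY} R. L. Graham, J. C. Lagarias, C. L. Mallows, A. R. Wilks and C. H. Yan, \emph{Apollonian circle packings: number theory}, J. Number Theory \textbf{100} (2003), 1--45.

\bibitem{HKRS} S. Haag, C. Kertzer, J. Rickards and K. E. Stange, \emph{The local-global conjecture for Apollonian circle packings is false}, Ann. of Math. (2) \textbf{200} (2024), 749--770.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

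\bibitem{Kl} H. D. Kloosterman, \emph{On the representation of numbers in the form $ax^2+by^2+cz^2+dt^2$}, Acta Math. \textbf{49} (1926), 407--464.

\bibitem{LMW} J. C. Lagarias, C. L. Mallows and A. R. Wilks, \emph{Beyond the Descartes circle theorem}, Amer. Math. Monthly \textbf{109} (2002), 338--361.

\bibitem{RS} J. Rickards and K. E. Stange, \emph{Eisenstein circle packings and the Eisenpint Schmidt arrangement}, arXiv:2605.16053.

\bibitem{Sa} P. Sarnak, \emph{Letter to J. Lagarias about integral Apollonian packings}, 2007.

\bibitem{SSWWZ} H. Shi, W. Shi, I. Whitehead, H. Williams-Tracy and J. Z. Zhang, \emph{The local-global conjecture is false for generalized circle packings}, arXiv:2510.21702.

\bibitem{Zh} X. Zhang, \emph{On the local-global principle for integral Apollonian 3-circle packings}, J. Reine Angew. Math. \textbf{737} (2018), 71--110.

\end{thebibliography}

\end{document}
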